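\documentclass[11pt,letterpaper]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[text={6.5in,9in}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1.\ }\em}{\smallskip}
\def\eps{\varepsilon}
\def\E{\mathbb E}
\def\I{\mathcal I}
\def\poly{\operatorname{poly}}
\def\tr{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Low-Rank Tests for Nearest Neighbors and Closest Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We improve the proximity algorithms of Alman, Chan, and Williams (FOCS'16) by adapting the polynomial method to the input points. For $n$ points in dimension $d=c\log n$ we obtain the following.
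\begin{itemize}
\item {\bf Offline Hamming Nearest (and Farthest) Neighbors:} a \emph{deterministic} algorithm with running time $n^{2-1/O(\sqrt c\log c)}$. The earlier bounds were $n^{2-1/O(\sqrt c\log^{3/2}c)}$ randomized and $n^{2-1/O(c\log^2c)}$ deterministic.
\item {\bf Exact Closest Pair:} a deterministic algorithm for the (uncolored) problem with running time $n^{2-1/O(\log c)}$, in Hamming and in Euclidean space. The dependence on $c$ improves exponentially, and now matches the best known for Orthogonal Vectors.
\item {\bf Approximate Closest Pair:} a randomized $(1+\eps)$-approximation in $\ell_1$ or $\ell_2$, in any dimension, in time near $dn+n^{2-\Omega(1/\log(1/\eps))}$. The best previous saving in the exponent was $\eps^{1/3}/\log^{2/3}(1/\eps)$.
\end{itemize}
The last two results rest on a dimension-free structure theorem. Every large spherical code has a large subcode in which, after a shift of the origin, even high moments of the inner product are far below the bound allowed by the minimum distance.
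\end{abstract}

\section{Introduction}

The fastest known algorithms for many high-dimensional proximity problems follow one plan. Find a low-rank matrix whose entry $H(x,y)$ is large when the points $x$ and $y$ are close and small otherwise. Add up the entries over groups of $s$ points by fast matrix multiplication, and inspect only the groups with a large sum. This saves a factor of about $s$ over exhaustive search.

Building on Valiant~\cite{Val15} and on Alman and Williams~\cite{AW15}, Alman, Chan, and Williams~\cite{ACW16} took $H$ to be a probabilistic polynomial threshold function. For $n$ red and $n$ blue points in $\{0,1\}^{c\log n}$, they find every red point's nearest blue neighbor in randomized time $n^{2-1/O(\sqrt c\log^{3/2}c)}$, or in deterministic time $n^{2-1/O(c\log^2c)}$. For $(1+\eps)$-approximate neighbors their exponent is $2-\Omega(\eps^{1/3}/\log(1/\eps))$. They later improved it to $2-\Omega(\eps^{1/3}/\log^{2/3}(1/\eps))$, and gave deterministic approximation algorithms in Hamming space that save about $\sqrt\eps$ in the exponent~\cite{ACW20}.

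To our knowledge these bounds have remained the best, even for the special case of finding the closest pair in a single set (see \cite{KM19,AAZ24}). In contrast, Orthogonal Vectors can be solved in time $n^{2-1/O(\log c)}$ \cite{AWY15,CW16}, and the closest pair of \emph{uniformly random} binary points can be found in time $n^{2-\Omega(\log\log c/\log c)}$ \cite{AAZ24}. It is natural to ask for a logarithmic dependence on $c$ in the worst case.

\subsection{Our Results}

Throughout, $d=c\log n$ with $c\ge2$, $[U]=\{0,\dots,U-1\}$, and $O^*$ hides factors $\poly(d\log(nU))$.

\textbf{Offline Hamming Nearest Neighbor Search.} Our first result strengthens Theorem~1.4 of \cite{ACW16}. It removes the randomness, lowers the exponent, and slightly widens the range of dimensions.

\begin{theorem}\label{thm:ham}
Let $d=c\log n\ll\log^3n/\log^4\log n$. For $n$ red and $n$ blue points in $\{0,1\}^d$, exact nearest (or farthest) blue neighbors of all red points can be found in deterministic time $n^{2-1/O(\sqrt c\log c)}$.
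\end{theorem}

The gain of $\sqrt{\log c}$ comes from discarding distant pairs by coordinate sampling, in the spirit of the simplified approximation algorithm of \cite{ACW20}. The new part is the derandomization, which improves the deterministic saving quadratically.

\textbf{Closest Pair.} For closest pair we obtain the logarithmic dependence.

\begin{theorem}\label{thm:cp}
The Euclidean closest pair among $n$ points in $[U]^d$ can be found in deterministic time $O^*(n^{2-1/O(\log c)})$. The case $U=2$ is Hamming closest pair.
\end{theorem}

\begin{theorem}\label{thm:approx}
For $\eps\in(0,1/2)$ and any $d$, a $(1+\eps)$-approximate $\ell_1$ or $\ell_2$ closest pair among $n$ points in $[U]^d$ can be found in randomized time $(dn+n^{2-\Omega(1/\log(1/\eps))})\cdot\poly(\eps^{-1}\log(nU))$.
\end{theorem}

In every polylogarithmic dimension, Theorem~\ref{thm:cp} gives time $n^{2-1/O(\log\log n)}$, whereas the algorithm of \cite{ACW16} stops being nontrivial near dimension $\log^3n$. By a reduction of Karthik and Manurangsi~\cite{KM19}, time $n^{2-\Omega(1)}$ with one constant for all polylogarithmic dimensions would refute the Orthogonal Vectors Hypothesis. Under the same hypothesis, the red--blue Euclidean problem with $O(\log n)$-bit coordinates needs time $n^{2-o(1)}$ already for $d=\log n$ \cite{Wil18}. So in logarithmic dimension the colored and uncolored problems behave differently.

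\textbf{Separated Sets and Nets.} Call a set \emph{$r$-separated} if any two of its points have Euclidean distance at least $r$. In the next two statements, $r^2$ is a positive integer. Theorem~\ref{thm:cp} follows from a red--blue result.

\begin{theorem}\label{thm:join}
Given two $r$-separated sets $A,B\subseteq[U]^d$ of at most $n$ points each, all pairs in $A\times B$ at distance at most $r$ can be listed in deterministic time $O^*(n^{2-1/O(\log c)})$.
\end{theorem}

\begin{corollary}\label{cor:net}
An $r$-net (a maximal $r$-separated subset) of $n$ points in $[U]^d$ can be found in deterministic time $O^*(n^{2-1/O(\log c)})$.
\end{corollary}

Earlier high-dimensional net algorithms~\cite{AEKP17,ARWW19} are approximate and inherit the exponents of \cite{Val15,ACW16}.

\textbf{A Structure Theorem.} Define the \emph{excess} of a point $x$ about a center $o$ by $\tau_o(x):=\|x-o\|^2-r^2/2$. Then
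\begin{equation}\label{eq:ip}
\ip{x-o}{y-o}=\frac{\tau_o(x)+\tau_o(y)}2-\frac{\|x-y\|^2-r^2}2 .
\end{equation}
So in an $r$-separated set with excess at most $u$, distinct points have inner product at most $u$. We show that in a large subset, about a suitable center, nearly all inner products are far smaller. Write $\|W\|_k:=(\E|W|^k)^{1/k}$.

\begin{theorem}\label{thm:structure}
For every $\theta\in(0,1)$ there is a $C$ with the following property. Let $k\ge C$ be even, $u>0$, and $\Gamma\ge\max\{2,1+r^2/u\}$. Let $S_0$ be an $r$-separated set of at least $\Gamma^{Ck}$ points, all with excess at most $u$ about a given center. In deterministic polynomial time we can find $S\subseteq S_0$ with $|S|\ge2^{-Ck}|S_0|$, a center $o$, and a number $t\le u$, such that
\begin{itemize}
\item $t-\theta u\le\tau_o(x)\le t$ for all $x\in S$;
\item $\|\ip{X-o}{X'-o}\|_k\le\theta u$ for independent uniform $X,X'\in S$.
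\end{itemize}
\end{theorem}

On such a subset a plain power of the inner product is a good enough test, as it is on random inputs~\cite{Val15,AAZ24}. Reducing worst-case inputs to random-looking ones by extracting clusters is the theme of data-dependent hashing~\cite{AR15}. Our proof combines a density increment in the style of weak regularity~\cite{FK99} with positivity of the kind behind the Welch bound~\cite{Wel74}. Its new ingredient is inequality~\eqref{eq:three} below, which links the moment generating function of the inner product at three scales.

\textbf{What Is Not Proved.} The statement one would most like is time $n^{2-1/O(\log c)}$ for \emph{arbitrary} red and blue sets in Hamming space. We prove this bound only for closest pair and under the separation hypothesis of Theorem~\ref{thm:join}. For arbitrary colored sets our result is Theorem~\ref{thm:ham}, and we do not improve the approximate red--blue bound of \cite{ACW20}.

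\section{Preliminaries}

\textbf{Notation.} We write $\log$ for $\log_2$, and $[P]$ for the indicator of a predicate $P$. A primed random variable is an independent copy.

\textbf{Rectangular Matrix Multiplication.} A matrix $H$ on $A\times B$ has \emph{explicit rank} $R$ if $H(x,y)=\ip{\mathbf a(x)}{\mathbf b(y)}/e(y)$, where $\mathbf a(x),\mathbf b(y)\in\mathbb Z^R$ and $e(y)\in\mathbb Z_{>0}$ have $O^*(1)$-bit entries and are computable in $O^*(R)$ time. Explicit ranks add under sums and multiply under entrywise products.

\begin{lemma}\label{lem:groups}
Let $H$ have explicit rank $R$, let $|A|\le a$ and $|B|\le b$, and suppose $\min\{a/s,b\}\ge R^6$. Split $A$ into at most $\lceil a/s\rceil$ groups $G$ of size at most $s$. Then all sums $\sum_{x\in G}H(x,y)$ can be computed in time $O^*(ab/s+(a+b)R)$.
\end{lemma}
\begin{proof}
Add the vectors $\mathbf a(x)$ within each group. What remains is a $\lceil a/s\rceil\times R\times b$ matrix product. Coppersmith~\cite{Cop82} multiplies an $N\times N^{0.172}$ matrix by an $N^{0.172}\times N$ matrix with $O(N^2\log^2N)$ field operations. Apply this to blocks with $N=R^6$, modulo $O^*(1)$ small primes.
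\end{proof}

\textbf{Discrete Chebyshev Polynomials.} We use the exact case of \cite[Theorem~1.2]{ACW16}.

\begin{fact}\label{fact:cheb}
For integers $W,s\ge2$ one can construct a rational polynomial $P$ of degree $O(\sqrt{W\log(sW)})$ with $|P(i)|\le1$ for $i=0,\dots,W-1$ and $P(W)\ge s$.
\end{fact}

\textbf{Positivity.} Independent, finitely supported random vectors satisfy $\E\ip{V_1}{V_2}^j=\ip{\E V_1^{\otimes j}}{\E V_2^{\otimes j}}$. Together with Cauchy--Schwarz, this gives the next fact.

\begin{fact}\label{fact:psd}
$\E\ip{V}{V'}^j\ge0$ for every $j$. For every polynomial $P$ with nonnegative coefficients,
\[(\E P(\ip{V_1}{V_2}))^2\le \E P(\ip{V_1}{V_1'})\cdot\E P(\ip{V_2}{V_2'}).\]
\end{fact}

\begin{fact}[Rankin~\cite{Ran55}]\label{fact:rankin}
For $\sigma>0$, at most $1+r^2/(2\sigma)$ points of an $r$-separated set have excess at most $-\sigma$ about a given center.
\end{fact}
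\begin{proof}
For $N$ such points, \eqref{eq:ip} gives $0\le\|\sum(x-o)\|^2\le Nr^2/2-N(N-1)\sigma$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $v_1,\dots,v_N$ satisfy $\|v_i\|^2\le\Gamma$, and $\ip{v_i}{v_{i'}}\le1$ for $i\ne i'$. Let $j\ge2$ be even. Let $X$ and $Y$ be drawn independently from this list, from two distributions that give each index probability at most $\Gamma^{-j-1}$. Then $\|\ip XY\|_j\le2$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:psd} it suffices to treat $Z=\ip X{X'}$. The odd moment $\E Z^{j+1}$ is nonnegative, so $\E|Z|^{j+1}\le2\E\max\{Z,0\}^{j+1}$. Distinct indices and equal indices each contribute at most $1$ to the last expectation. Hence $\|Z\|_j\le\|Z\|_{j+1}\le4^{1/3}$.
\end{proof}

\section{Derandomizing Offline Hamming Nearest Neighbor Search}

We need a small family of coordinate samples with a \emph{multiplicative} guarantee. The generator of Impagliazzo, Nisan, and Wigderson~\cite{INW94} provides one if each level uses its own expander.

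\begin{lemma}\label{lem:sampler}
Let $m$ be a power of two. In time $\poly(d2^m)$ we can construct a multiset $\I\subseteq[d]^m$ of size at most $d2^{O(m)}$ such that every $w:[d]\to[0,2]$ with mean $\bar w\ge1/2$ satisfies
\[\tfrac12\bar w^m\le\E_{I\in\I}\prod_{i=1}^m w(I_i)\le2\bar w^m .\]
\end{lemma}
\begin{proof}
Let $\I_1=[d]$. Given $\I_j$, place on it an explicit regular expander with normalized second singular value at most $\lambda_j=16^{-j}/(12m)$ and degree $\lambda_j^{-O(1)}$ (see \cite{Vad12}). Let $\I_{2j}$ consist of the concatenations $II'$ over its directed edges. Then $\I:=\I_m$ has size at most $d2^{O(m+\log^2m)}=d2^{O(m)}$.

Let $a_j$ be the mean of $\prod_i w(I_i)$ over $\I_j$. We show by induction that $|\ln(a_j/\bar w^j)|\le(j-1)/(2m)$. Expander mixing gives $|a_{2j}-a_j^2|\le4^j\lambda_j$, and the hypothesis gives $a_j^2\ge4^{-j}/e$. Thus $|a_{2j}/a_j^2-1|\le1/(4m)$, so $|\ln(a_{2j}/a_j^2)|\le1/(2m)$. This completes the induction, and $e^{1/2}<2$.
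\end{proof}

\begin{reminder}{Theorem~\ref{thm:ham}}
For $d=c\log n\ll\log^3n/\log^4\log n$, offline Hamming nearest (or farthest) neighbors can be found in deterministic time $n^{2-1/O(\sqrt c\log c)}$.
\end{reminder}

\begin{proof}
Complementing the blue points turns farthest neighbors into nearest neighbors. Quadruple $d$ by appending zeros to all points. For a red--blue pair $(x,y)$, put $z_i=[x_i=y_i]$ and $\alpha=\frac1d\sum_iz_i$, so that $\alpha\ge3/4$.

We run one stage for each $\alpha_0=1,1-1/d,\dots,3/4$, and discard a red point once its neighbor is found. During a stage all remaining pairs therefore have $\alpha\le\alpha_0$. Call a pair \emph{tight} if $\alpha=\alpha_0$. The task of the stage is to find a tight pair for every red point that has one.

\textbf{1. Parameters.} Take $\I$ from Lemma~\ref{lem:sampler}, repeating all tuples equally often so that $|\I|\ge8^m$. Choose $m=\Theta(\log n)$ small enough that $2^m|\I|\le n^{0.01}$. For a small constant $\kappa>0$, set
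\[s=\lceil n^{\kappa/(\sqrt c\log c)}\rceil,\qquad W=\lceil4d\ln s/m\rceil=O(c\log s),\qquad\alpha_1=\alpha_0-W/d .\]
Then $s\le2^m$, $\alpha_1\ge2/3$, and $(\alpha_1/\alpha_0)^m\le e^{-mW/d}\le s^{-4}$. The bound on $d$ ensures that $s=(\log n)^{\omega(1)}$. Call a pair \emph{far} if $\alpha\le\alpha_1$.

Let $P$ be the polynomial of Fact~\ref{fact:cheb} for $W$ and $s^2$, and put $T(x,y)=P(d\alpha-d\alpha_1)/P(W)$. Then $T=1$ on tight pairs, and $|T|\le s^{-2}$ on pairs that are neither tight nor far. The degree of $P$ is at most some $q=\Theta(\sqrt c\log s)=\Theta(\kappa\log n/\log c)$. Encode bits as $\pm1$ and expand $T^2$ in the products $\prod_{i\in J}x_iy_i$ with $|J|\le2q$. This shows that $T^2$ has explicit rank at most $(ed/2q)^{2q}=n^{O(\kappa\log(1/\kappa))}\le n^{0.01}$.

\textbf{2. The test.} Fix a prime $p$ with $|\I|\le p\le2|\I|$, and a multiple $\pi\le1$ of $1/p$ with $s^2\le\pi|\I|\alpha_0^m\le2s^2$. A \emph{seed} is a pair $(a,b)\in\mathbb F_p^2$. It selects the $i$th tuple of $\I$ if $(ai+b)\bmod p<\pi p$. Under a random seed, the tuples are selected pairwise independently, each with probability $\pi$.

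Let $F(x,y)$ count the selected tuples on which $x$ and $y$ agree, and let $\bar F$ be its mean over seeds. Lemma~\ref{lem:sampler} with $w(i)=z_i$, and pairwise independence, give
\[\tfrac12s^2(\alpha/\alpha_0)^m\le\bar F\le4s^2(\alpha/\alpha_0)^m,\qquad \E(F-\bar F)^2\le\bar F\le4s^2 .\]
Define
\[H:=\frac{4(F-\bar F)^2}{s^4}+F\,T^2 .\]
For \emph{every} seed, $H\ge0$ on all pairs and $H\ge1$ on tight pairs. Indeed, on a tight pair the first term is at least $1$ if $F=0$, and the second is at least $1$ otherwise.

\textbf{3. Choosing the seed.} Let $\omega(x,y):=2\,\E_{I\in\I}\prod_i(2-z_{I_i}/\alpha_1)$. Each factor lies in $[1/2,2]$, so Lemma~\ref{lem:sampler} gives
\[(2-\alpha/\alpha_1)^m\le\omega\le4(2-\alpha/\alpha_1)^m.\]
Hence $\omega\ge1$ on far pairs. Since $v(2-v)\le1$ for all $v$, every pair has $\omega\bar F\le16s^2(\alpha_1/\alpha_0)^m\le16/s^2$. Define
\[\Phi:=\frac{4(F-\bar F)^2}{s^4}+\omega F+\frac F{s^4}.\]
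For every pair, the mean of $\Phi$ over seeds is at most $36/s^2$. Moreover $\min\{H,1\}\le\Phi$ on every pair that is not tight: either the pair is far and $F\ge1$, in which case $\Phi\ge1$, or else $FT^2\le F/s^4$.

A function of $m$ coordinates of $x$ and $y$ has rank at most $2^m$. So $F$, $F-\bar F$ and $\omega$ have explicit rank at most $n^{0.01}$, and $H$ and $\Phi$ have explicit rank $O(n^{0.02})$. In particular, $\sum_{x,y}\Phi(x,y)$ can be computed in time $O^*(n^{1.02})$ by summing the vectors on each side. We try all $O(n^{0.02})$ seeds, and keep one with $\sum_{x,y}\Phi\le36n^2/s^2$.

\textbf{4. The search.} Split the blue points into groups $G$ of size $s$, and compute all sums $\sum_{y\in G}H(x,y)$ by Lemma~\ref{lem:groups}. For each red $x$, scan the groups whose sum is at least $1$, stopping at the first tight pair. No tight pair is overlooked. An unsuccessful scan has $\sum_{y\in G}\Phi(x,y)\ge1$, so there are at most $36n^2/s^2$ of them. There are at most $n$ successful scans. A stage therefore takes time $O^*(n^2/s)$, and all stages together take time at most $n^2/\sqrt s$ for large $n$.
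\end{proof}

\section{Moments of Separated Sets}

We first describe the idea behind Theorem~\ref{thm:structure}. Let $Z$ be the inner product of two random points, and let $\phi(\beta)=\ln\E e^{\beta Z}$. Suppose the set has no dense cluster. Then $4$-cycles weighted by $e^{\beta Z}$ are no more frequent than in a random graph. With Cauchy--Schwarz, this yields roughly
\[4\phi(\lambda\beta)\le\phi(\lambda^2\beta)+4\phi(\beta).\]
For $\lambda=7/4$, the inequality forces $\phi$ to double whenever $\beta$ grows by the factor $7/4$. So $\phi$ grows superlinearly. But separation gives $\phi(\beta)\le\beta u$ for large $\beta$, and therefore $\phi(\beta)\ll\beta u$ a constant number of scales lower.

The proof has to remove dense clusters at all scales at once. It also has to truncate the exponential, because otherwise the pairs $X=X'$ would dominate.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
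Rescale so that $u=1$. Let $h$ be the least integer with $2(7/8)^h\le\theta/4$, and let $\eta=1/(40h)$. Define $\beta=\Theta_\theta(k)$ by $\beta(4/7)^h=4k/\theta$. Put $J=\lceil\log_{1.4}\beta\rceil$, and for $0\le j\le J$ set
\[\beta_j=\beta(4/7)^j,\qquad\delta_j=\eta(5/6)^j,\qquad\delta=\delta_J/100,\qquad\xi=e^{-\beta},\qquad N_0=\Gamma^{100\beta}.\]
We may assume that $k$ is large in terms of $\theta$. Then
\begin{equation}\label{eq:params}
J\ge h,\qquad\delta\le\theta,\qquad1/\delta\le\beta^{0.6},\qquad\beta_J\le0.8^J\le\delta,\qquad\beta_J\delta\ge\beta^{-2}.
\end{equation}
A random point is \emph{spread} if it takes each value with probability at most $1/N_0$. Define
\[D(x,y)=\max\{0,(\|x-y\|^2-r^2)/2\},\qquad K_j(x,y)=e^{-\beta_jD(x,y)}\in(0,1].\]
These do not depend on any center. The algorithm maintains a set $S$, a center $o$, and numbers $t\in[-1,1]$ and $g_0,\dots,g_J\le2$, with two invariants:
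\begin{itemize}
\item[(I)] $t-\delta\le\tau_o(x)\le t$ for all $x\in S$.
\item[(II)] For all $j$ and all $T\subseteq S$ with $|T|\ge N_0$, the mean of $K_j$ on $T\times T$ is at least $e^{-\beta_jg_j}$.
\end{itemize}

\textbf{1. An approximate Cauchy--Schwarz inequality.} Assume (I). On $S\times S$, write $Z(x,y)=\ip{x-o}{y-o}$ and $Z^*(x,y)=t-D(x,y)$. Thus $e^{\beta_jZ^*}=e^{\beta_jt}K_j$. By \eqref{eq:ip},
\[Z^*\le1,\qquad Z^*\le Z+\delta,\qquad|Z|\le\Gamma\quad\text{everywhere},\qquad\text{and}\quad Z\le Z^*\quad\text{for }x\ne y.\]
Let $Q$ be odd with $60\beta\le Q+1\le60\beta+2$, and let $P(z)=\sum_{i\le Q}z^i/i!$.

Let $0\le a\le\beta$. Let $W$ be a sum of at most four terms $aZ(X,Y)$, where in each term $X$ and $Y$ are independent spread points of $S$. Let $W^*$ be the same sum with $Z^*$ in place of $Z$. We claim that
\begin{equation}\label{eq:trunc}
e^{-4a\delta}\,\E e^{W^*}-\xi\ \le\ \E P(W)\ \le\ \E e^{W^*}+\xi .
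\end{equation}
The event that some term has $X=Y$ has probability at most $4/N_0$. On it, $|P(W)|$ and $e^{W^*}$ are at most $\Gamma^Qe^{4\beta}$, so it contributes at most $\xi/4$ in absolute value to each expectation. Off this event, $W^*-4a\delta\le W\le W^*\le4\beta$, and Taylor's theorem gives $|P(W)-e^W|\le e^{4\beta}|W|^{Q+1}/(Q+1)!$. Lemma~\ref{lem:moments} gives $\|W\|_{Q+1}\le8\beta$. So the Taylor error has mean at most $e^{4\beta}(8e/60)^{Q+1}\le e^{-56\beta}$. This proves \eqref{eq:trunc}.

Now let $V_1=\sqrt a\sum_i(X_i-o)$ and $V_2=\sqrt b\sum_i(Y_i-o)$, where $a,b\in[\beta_J,\beta]$, each sum has one or two terms, and all the points are independent and spread. Write $\ip{\cdot}{\cdot}^*$ for an inner product that is expanded bilinearly, with $Z^*$ then replacing $Z$. By Fact~\ref{fact:psd}, $A_i:=\E P(\ip{V_i}{V_i'})\ge1$. So \eqref{eq:trunc} gives
\begin{equation}\label{eq:lower}
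\E e^{\ip{V_i}{V_i'}^*}\ge(1-\xi)A_i\ge1-\xi .
\end{equation}
Fact~\ref{fact:psd} and \eqref{eq:trunc} also give $e^{-4\sqrt{ab}\,\delta}\,\E e^{\ip{V_1}{V_2}^*}\le(1+\xi)\sqrt{A_1A_2}$. Since $\frac{1+\xi}{1-\xi}\le e^{\beta_J\delta}$, we conclude that
\begin{equation}\label{eq:cs}
\big(\E e^{\ip{V_1}{V_2}^*}\big)^2\le e^{10\sqrt{ab}\,\delta}\;\E e^{\ip{V_1}{V_1'}^*}\;\E e^{\ip{V_2}{V_2'}^*}.
\end{equation}

\textbf{2. The algorithm.} Suppose all excesses are at most $t_0\le1$. To \emph{pass to a shell}, discard the points of excess below $-1$; by Fact~\ref{fact:rankin} there are at most $\Gamma$ of them. Then keep the points whose excess lies in the most popular interval $[t-\delta,t]$, among $t=t_0,t_0-\delta,\dots$. This keeps an $\Omega(\delta)$ fraction of the points, and establishes (I) with $-1\le t\le t_0$.

Start from $S_0$, pass to a shell, and set all $g_j=2$. Invariant (II) holds by \eqref{eq:lower}, because $e^{-\beta_jt}(1-\xi)\ge e^{-2\beta_j}$. Then apply the following moves as long as one is available. Expectations are over uniform points of the current $S$ unless stated otherwise.

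\emph{Move A.} Let $v=\E X-o$. If $\|v\|^2\ge\delta$, keep the points with $\ip{x-o}v\ge\|v\|^2/2$, replace $o$ by $o+v/2$, and pass to a shell with $t_0=t-\delta/4$.

The function $\ip{x-o}v=\E Z(x,X)$ has mean $\|v\|^2$ and is at most $1+\Gamma/|S|\le2$. So at least a $\delta/4$ fraction of the points is kept before passing to the shell. The excess of each drops by $\ip{x-o}v-\|v\|^2/4\ge\delta/4$. Thus (I) is restored, and (II) is inherited by subsets. There are at most $8/\delta$ such moves, each keeping an $\Omega(\delta^2)$ fraction of the points.

\emph{Move B$_j$.} Put $\rho_j=e^{-\beta_j(g_j-\delta_j)}$ and $\zeta_j=2^{-\lceil12\beta_j\rceil}/(6\beta^2)$. A \emph{candidate} is either the constant function $1$ on $S$ or a row $K_j(x_0,\cdot)$ with $x_0\in S$. For a candidate $f$, let
\[(K_jf)(x)=\E[K_j(x,X)f(X)],\qquad a_f=\E[f\cdot K_jf],\qquad T_f=\{x\in S:(K_jf)(x)^2\ge\rho_ja_f\}.\]
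If some candidate has $\E f\ge\zeta_j$ and $|T_f|\ge\zeta_j|S|$, replace $S$ by $T_f$ and $g_j$ by $g_j-\delta_j/2$.

To check (II), let $X$ be uniform on some $T\subseteq T_f$ with $|T|\ge N_0$. Let $Y$ be drawn from the old $S$ with probability proportional to $f$. It is spread as long as $|S|\ge N_0/\zeta_j$. The definition of $T_f$ gives $(\E K_j(X,Y))^2\ge\rho_j\E K_j(Y,Y')$. So \eqref{eq:cs} with $a=b=\beta_j$ gives
\[\E K_j(X,X')\ge\rho_je^{-10\beta_j\delta}\ge e^{-\beta_j(g_j-\delta_j/2)},\]
as required. Since $K_j\le1$, invariant (II) forces $g_j\ge0$. So Move B$_j$ occurs at most $4/\delta_j$ times.

Altogether, $\log|S|$ decreases by at most
\[O\Big(\frac{\log\beta}\delta\Big)+\sum_{j=0}^J\frac4{\delta_j}\big(12\beta_j+O(\log\beta)\big)=O_\theta(k).\]
Here we used $\beta_j/\delta_j=(\beta/\eta)(24/35)^j$ and \eqref{eq:params}. Choose $C$ large. By induction over the moves, $|S|\ge\max\{2^{-Ck}|S_0|,\,2N_0/\zeta_0\}$ holds throughout, which justifies the size assumptions made above. The algorithm stops after $\poly(k)$ moves. It remains to bound the $k$th moment on the final set.

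\textbf{3. Few $4$-cycles.} Fix $j$, and write $K,\rho,\zeta$ for $K_j,\rho_j,\zeta_j$. Let
\[c_4=\E\,K(X_1,X_3)K(X_1,X_4)K(X_2,X_3)K(X_2,X_4).\]
We claim that $c_4\le\rho^4+6\zeta$. This is trivial if $\rho\ge1$, so let $\rho<1$.

Consider a candidate with $\E f\ge\zeta$. Move B$_j$ is unavailable, so $Kf\le\sqrt{\rho a_f}$ outside a $\zeta$ fraction of $S$. Also $0\le f,Kf\le1$ everywhere. Hence $a_f\le\sqrt{\rho a_f}\,\E f+\zeta$, and the AM--GM inequality gives $a_f\le\rho(\E f)^2+2\zeta$. Therefore
\[\E[(Kf)^2]\le\rho a_f+\zeta\le\rho^2(\E f)^2+3\zeta .\]
The resulting bound on $\E[(Kf)^2]$ also holds when $\E f<\zeta$, since $Kf\le\E f$. Apply it to each row, whose mean is $(K1)(x_0)$, and average over $x_0$. Then apply it to $f=1$. We get
\[c_4\le\rho^2\,\E[(K1)^2]+3\zeta\le\rho^4+6\zeta,\]
as claimed.

Now $\rho\ge e^{-2\beta_j}$ and $\beta_j\delta_j\ge\beta^{-2}$, so $6\zeta\le\rho^4\beta_j\delta_j$. Invariant (II) with $T=S$ gives $\rho\le e^{\beta_j\delta_j}\E K(X,X')$. Thus
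\begin{equation}\label{eq:c4}
c_4\le e^{5\beta_j\delta_j}\,(\E K_j(X,X'))^4 .
\end{equation}

\textbf{4. Three scales.} Let $\phi_j=\ln\E e^{\beta_jZ^*(X,X')}$. For $2\le j\le J$, apply \eqref{eq:cs} to
\[V_1=\sqrt{\beta_{j-2}}\,(X_0-o),\qquad V_2=\sqrt{\beta_j}\,\big((X_1-o)+(X_2-o)\big).\]
We have $\sqrt{\beta_{j-2}\beta_j}=\beta_{j-1}$. Conditioning on $X_0$ and using Jensen's inequality gives $\E e^{\ip{V_1}{V_2}^*}\ge e^{2\phi_{j-1}}$. Next, $\E e^{\ip{V_1}{V_1'}^*}=e^{\phi_{j-2}}$. Finally, by \eqref{eq:c4},
\[\E e^{\ip{V_2}{V_2'}^*}=e^{4\beta_jt}c_4\le e^{4\phi_j+5\beta_j\delta_j}.\]
Since $10\beta_{j-1}\delta\le\beta_j\delta_j$, we obtain
\begin{equation}\label{eq:three}
4\phi_{j-1}\le\phi_{j-2}+4\phi_j+6\beta_j\delta_j .
\end{equation}
Put $y_j=2^j\phi_j$, and note that $2^j\beta_j\delta_j=\eta\beta(20/21)^j$. Multiplying \eqref{eq:three} by $2^{j-2}$ gives
\[y_{j-1}-y_{j-2}\le y_j-y_{j-1}+\tfrac32\eta\beta(20/21)^j .\]
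Summing, we get $y_i-y_{i-1}\le y_J-y_{J-1}+32\eta\beta$ for all $1\le i\le J$.

We now bound the last difference. Move A is unavailable, so $\E Z^*\le\|\E X-o\|^2+\delta\le2\delta$. Also $\E(Z^*)^2\le1+\E Z^2\le5$ by Lemma~\ref{lem:moments}. Since $e^z\le1+z+z^2$ for $z\le1$, we have $\phi_J\le\beta_J(2\delta+5\beta_J)\le\beta_J\delta_J$, and so $y_J\le\eta\beta$. By \eqref{eq:lower}, $y_{J-1}\ge-2^J\xi\ge-\eta\beta$. Hence every difference $y_i-y_{i-1}$ is at most $34\eta\beta$.

Because $Z^*\le1$, we have $y_0\le\beta$. Therefore $y_h\le\beta+34h\eta\beta\le2\beta$, which says that
\[\phi_h\le2(7/8)^h\beta_h\le(\theta/4)\beta_h=k .\]
All moments of $Z$ are nonnegative and $k\le Q$. So by \eqref{eq:trunc},
\[\frac{\beta_h^k}{k!}\,\E Z^k\le\E P(\beta_hZ)\le e^k+\xi\le4^k .\]
Thus $\|Z\|_k\le4k/\beta_h=\theta$. Together with (I), this proves the theorem.
\end{proof}

\begin{remark}\rm
For rational input, the algorithm needs only finite precision. Irrational numbers are compared only in Move B$_j$, where there is slack. The set $T_f$ may also include points that miss its defining inequality by a factor $e^{-\beta_j\delta}$, and candidates with $\E f\ge\zeta_j/2$ may also be accepted. Since $D\le2\Gamma$, $\poly(k,\Gamma)$ bits of precision suffice. Each Move A adds $O(\log|S_0|)$ bits to the common denominator of $o$.
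\end{remark}

\section{Exact and Approximate Closest Pair}

Fix $\theta=2^{-9}$, and let $C\ge25$ be as in Theorem~\ref{thm:structure}. Let $M=\lceil n^\gamma\rceil$ for a small absolute constant $\gamma$, chosen below. Let $k$ be the largest even integer such that
\[\Gamma^{4Ck}\le M,\qquad\text{where }w=1+d/k\text{ and }\Gamma=45w .\]
For $k=\kappa\log n/\log c$ with $\kappa$ small, we have $k\log\Gamma=O(\kappa\log(1/\kappa))\log n$. Hence $k=\Omega(\log n/\log c)$. We may assume $k\ge C$: otherwise $\log n/\log c=O(1)$, and exhaustive search meets all the claimed bounds. Put
\[s=2^{k/2}=n^{\Omega(1/\log c)},\qquad R=\binom{d+k}k\le(ew)^k .\]
Both are at most $\Gamma^k\le M^{0.01}$.

Call a set $S$ a \emph{good cluster} if $|S|\ge\sqrt M$, and it comes with a center $o$ and a number $t\ge r^2/(4\Gamma)$ such that
\[\tau_o(x)\ge t\ \text{ for all }x\in S,\qquad\|\ip{X-o}{X'-o}\|_k\le t/128\ \text{ for uniform }X,X'\in S .\]

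\begin{lemma}\label{lem:find}
Let $r'\ge r$. Given an $r'$-separated set of $M$ points and a ball of radius $6r'$ containing it, we can find a good cluster inside the set in time $O^*(M^{O(1)})$.
\end{lemma}
\begin{proof}
Start with $u=36r'^2$, and apply Theorem~\ref{thm:structure} with $r'$ in place of $r$. If the returned number is below $u/2$, halve $u$ and repeat on the returned set and center. Otherwise stop, and set $t=u/4$.

We show that $u$ never becomes too small. Let $S$ and $o$ be the output of any call. By Fact~\ref{fact:rankin}, at most three points of $S$ have $\|x-o\|^2\le r'^2/4$. The second-moment matrix $\Sigma$ of $(X-o)^{\otimes k/2}$ has rank at most $R$. Hence
\[u^k\ge\E\ip{X-o}{X'-o}^k=\tr\Sigma^2\ge\frac{(\tr\Sigma)^2}R\ge\frac{(r'^2/4)^k}{4(ew)^k},\]
and so $u\ge r'^2/(22w)$. The next call, with $u/2$, therefore satisfies the hypothesis $1+r'^2/(u/2)\le\Gamma$. It also follows that there are at most $2\log\Gamma$ calls. The set thus keeps size at least $M\Gamma^{-2Ck}\ge\sqrt M\ge\Gamma^{Ck}$, so every call is valid.

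At the end, $t=u/4\ge r^2/(4\Gamma)$, and the moment is at most $\theta u=t/128$. Every point of $S$ has $\tau_o(x)\ge\|x-o\|^2-r'^2/2\ge u/2-\theta u\ge t$.
\end{proof}

A good cluster can be compared quickly with \emph{any} separated set, wherever that set lies.

\begin{lemma}\label{lem:compare}
Let $S$ be a good cluster, and let $B$ be an $r$-separated set of at most $n$ points. All pairs in $S\times B$ at distance at most $r$ can be listed in time $O^*(|S|n/s)$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:rankin}, at most $1+4\Gamma$ points $y\in B$ have $\tau_o(y)\le-t/2$. Compare these with $S$ directly. For the others, put
\[\sigma_y=\max\{t,\tau_o(y)\},\qquad\hat y=(y-o)/\sigma_y,\qquad H(x,y)=\big(4\ip{x-o}{\hat y}\big)^k\ge0 .\]
The matrix $H$ has explicit rank at most $R$. If $\|x-y\|\le r$, then \eqref{eq:ip} gives $\ip{x-o}{y-o}\ge(t+\tau_o(y))/2\ge\sigma_y/4$, so $H(x,y)\ge1$.

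For distinct $y,y'\in B$, separation and \eqref{eq:ip} give
\[t\ip{\hat y}{\hat y'}\le\frac{t(\sigma_y+\sigma_{y'})}{2\sigma_y\sigma_{y'}}\le1,\qquad t\|\hat y\|^2\le1+\frac{r^2}{2t}\le3\Gamma .\]
Pad the list of vectors $\hat y$ with zero vectors to length $n$, and note that $n\ge(3\Gamma)^{k+1}$. Lemma~\ref{lem:moments} shows that $\|\ip{\hat Y}{\hat Y'}\|_k\le2/t$ for uniform $\hat Y$. By Fact~\ref{fact:psd},
\[\sum_{x,y}H(x,y)\le|S|n\cdot4^k\Big(\frac t{128}\cdot\frac2t\Big)^{k/2}=\frac{|S|n}{s^2}.\]
Split $S$ into groups $G$ of size $s$. Compute all sums $\sum_{x\in G}H(x,y)$ by Lemma~\ref{lem:groups}, which applies because $|S|/s\ge R^6$. At most $|S|n/s^2$ of the sums reach $1$. Scanning those groups finds all the required pairs.
\end{proof}

\begin{reminder}{Theorem~\ref{thm:join}}
For $r$-separated sets $A,B\subseteq[U]^d$ of at most $n$ points each, all pairs in $A\times B$ at distance at most $r$ can be listed in deterministic time $O^*(n^{2-1/O(\log c)})$.
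\end{reminder}

\begin{proof}
Split $A$ into $O(n/M^3)$ blocks of at most $M^3$ points, and treat each block as follows. Let $Y_0$ be the block, and let $Y_i$ be a maximal $2^ir$-separated subset of $Y_{i-1}$. After $O(\log(dU))$ levels a single point remains.

Suppose some $Y_i$ has $M$ points within distance $6\cdot2^ir$ of one of its points. Then extract a good cluster by Lemma~\ref{lem:find}, compare it with $B$ by Lemma~\ref{lem:compare}, delete it from the block, and rebuild the sets $Y_i$. Over all blocks, the comparisons cost $O^*(n^2/s)$. The remaining work is $O^*(M^{O(1)})$ per block, and we choose $\gamma$ to make this $O^*(\sqrt n)$.

When there is no such $Y_i$, we search the rest of the block as in a navigating net~\cite{KL04}. Give each $z\in Y_{i-1}$ a parent in $Y_i$ within distance $2^ir$. Every parent has fewer than $M$ children. For $y\in B$, let $L_i$ consist of the points of $Y_i$ within distance $3\cdot2^ir$ of $y$. Then $|L_i|<M$, and every point of $L_{i-1}$ has its parent in $L_i$. So $L_0$, which contains all the required partners of $y$, can be computed from the top down in time $O^*(M^2)$. Over all blocks and all $y$, this costs $O^*(n^2/M)$.
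\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Check for repeated points by sorting. Split the input into $O(\sqrt n)$ blocks of size $\Theta(\sqrt n)$. By exhaustive search, find the smallest distance $r$ that occurs inside a block. Every block is then $r$-separated. Apply Theorem~\ref{thm:join} to each of the $O(n)$ pairs of blocks; this changes $c$ only by a constant factor. Return the closest pair seen.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
For $\ell_2$, multiply the points by a random $\pm1$ matrix with $O(\eps^{-2}\log n)$ rows. With high probability this preserves all distances within a factor $1\pm\eps$, up to a common scaling~\cite{Ach03}. Now apply Theorem~\ref{thm:cp} with $c=O(\eps^{-2})$.

For $\ell_1$, we use the random map from the proof of \cite[Theorem~1.5]{ACW16}. Given a threshold $t$, it sends the points to $\{0,1\}^{O(\eps^{-2}\log n)}$ in time $dn\cdot\poly(\eps^{-1}\log(nU))$. With high probability, every pair at distance at most $t$ ends up strictly closer than every pair at distance at least $(1+\eps)t$. For each power $t$ of $1+\eps$ up to $2dU$, find the closest pair of images by Theorem~\ref{thm:cp}. Return the best of these pairs in the original metric. Its distance is within a factor $(1+\eps)^2$ of optimal. In both cases, finish by rescaling $\eps$.
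\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:net}]
Let $N=\lceil n^{1/4}\rceil$. To \emph{accept} a point means to add it to the net and delete every point at distance less than $r$ from it, itself included. This takes $O^*(n)$ time.

While at least $N^2$ surviving points are unassigned, take $N^2$ of them and grow an $r$-separated subset greedily. If it reaches size $N$, assign these $N$ points to a new block. Otherwise one of its points is at distance less than $r$ from at least $N$ of the $N^2$ points, and we accept that point. There are at most $n/N$ rounds, each taking $O^*(n)$ time. Afterwards, accept surviving unassigned points one at a time until none is left.

The survivors now lie in at most $n/N$ separated blocks, and are at distance at least $r$ from every accepted point. Apply Theorem~\ref{thm:join} to all pairs of blocks, in total time $O^*((n/N)^2N^{2-1/O(\log c)})$. This lists the graph of surviving pairs at distance less than $r$. Add a maximal independent set of this graph to the net.
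\end{proof}

\section{Conclusion}

Two questions remain open.

First, can offline nearest neighbors for arbitrary red and blue points in $\{0,1\}^{c\log n}$ be found in time $n^{2-1/O(\log c)}$? Our proof needs the distance threshold to constrain pairs of the \emph{same} color, because the matrix of their inner products is positive semidefinite. Inner products between the two colors can crowd just below their maximum without forming any cluster. An example is $-\ip uv^2=\ip{u\otimes u}{-v\otimes v}$ for random unit vectors $u$ and $v$.

Second, is there a single $\delta>0$ such that Euclidean closest pair takes time $O(n^{2-\delta})$ for every constant $c$? This is a form of a question of Karthik and Manurangsi~\cite{KM19}, and it is open even for random points. A first step would be to match the average-case saving $\log\log c/\log c$ of \cite{AAZ24} in the worst case.

\end{document}
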